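\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HS}{\mathfrak{S}^2}
\newcommand{\FR}{\mathfrak{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\bx}{\mathbf{x}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\title{Asymptotic stability of lumps for the KP-I equation\\ in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
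\maketitle

\begin{abstract}
In this paper we prove the asymptotic stability of the lump of the KP-I equation, and of all multi-lump solutions with distinct velocities, in the scaling critical space $\dot H^{-1/2,0}(\R^2)$. Every solution starting near a multi-lump is global and decomposes into an exact multi-lump, a free wave and an error which tends to zero in the critical norm. No spatial weight is imposed on the perturbation. The proof treats the transverse variable as time and is based on the perturbation method in Schatten spaces used by Hoshiya for the orthonormal Strichartz estimates. With an endpoint form of this method and a completeness theorem for squared eigenfunctions, we construct coordinates near a multi-lump in which the flow is explicit.
\end{abstract}

\section{Introduction}
In this paper we determine the large time behavior of real solutions to the KP-I equation
\begin{equation}
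\partial_x(\partial_tu+\partial_x^3u-6u\partial_xu)=3\partial_y^2u,\qquad u(0)=u_0,\qquad (x,y)\in\R^2, \tag{KP}\label{KP}
\end{equation}
which start near its solitary waves. The basic solitary wave is the lump
\begin{equation}\label{lump}
-2\partial_x^2\log\big((x-3t)^2+y^2+1\big).
\end{equation}
It was found in \cite{MZ}, together with solutions describing the collision of $n$ lumps. The orbital stability of the set of ground states in the energy space was proved by de Bouard--Saut \cite{dBS}, and that of the lump by Liu--Wei \cite{LW} (see also \cite{LWY}). These results keep the solution near the orbit of one lump, but they give no convergence. Large time asymptotics were computed formally in \cite{MST1} and proved for small localized data in \cite{HN}, \cite{HIT} and \cite{DLP}, where no lump is present. To our knowledge the asymptotic stability of the lump has remained open, even for smooth and localized perturbations. We prove it for any number of lumps and at the critical regularity.

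Let $X=\dot H^{-1/2,0}(\R^2)$ be the space of tempered distributions whose Fourier transform belongs to $|\xi|^{1/2}L^2(\R^2_{\xi,\eta})$, with the norm
\[
\|u\|_X=2^{-1/2}\big\||\partial_x|^{-1/2}u\big\|_{L^2(\R^2)}.
\]
This norm is invariant under the scaling $u\mapsto\lambda^2u(\lambda x,\lambda^2y)$ of \eqref{KP}. We write $X^\infty$ for the space of $u$ with $\partial^\gamma u\in X$ for all multi-indices $\gamma$, and $E=\{u: u,\partial_xu,\partial_x^{-1}\partial_yu\in L^2\}$ for the energy space. The free flow is $e^{tA}$, where $A=-\partial_x^3+3\partial_x^{-1}\partial_y^2$.

Let $\cP_n$ be the set of $p=(z,c)\in\C^n\times\C^n$ such that $z_1,\dots,z_n$ are distinct and $\im z_j>0$. For $p\in\cP_n$ we set
\begin{gather*}
Z_j=x-2z_jy+c_j,\qquad F_j(s)=(Z_j+s)e^{iz_js},\\
\Theta_p(x,y)=\det\big(\langle F_j,F_{j'}\rangle_{L^2(0,\infty)}\big)_{j,j'},\qquad Q_p=-2\partial_x^2\log\Theta_p,
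\end{gather*}
and $p(t)=\big(z,(c_j+12z_j^2t)_j\big)$. Then $Q_{p(t)}$ is the $n$-lump solution with velocities $(12|z_j|^2,12\re z_j)$. The choice $n=1$, $p=(i/2,-1)$ gives \eqref{lump}. Our main result is the following.

\begin{thm}\label{main}
Let $n\ge1$ and $p_0\in\cP_n$. There exist $\delta,C>0$ such that the following hold on the set $\mathcal U$ of real $u_0\in X$ with $\|u_0-Q_{p_0}\|_X<\delta$.
\begin{enumerate}
\item For $u_0\in\mathcal U\cap X^\infty$, \eqref{KP} has a unique solution $u\in C(\R;X^\infty)$. The map $u_0\mapsto u$ extends uniquely to a map $\mathcal U\to C(\R;X)$ which is continuous for the locally uniform convergence in time, and $u_0\mapsto u(t)$ is $C^\infty$ for each $t$. If $u_0\in\mathcal U\cap E$, then $u$ is the finite energy solution of \cite{IKT}.
\item For every $u_0\in\mathcal U$ there exist $p\in\cP_n$ and $u_\pm\in X$ such that
\begin{gather}
|p-p_0|+\sup_{t\in\R}\|u(t)-Q_{p(t)}\|_X\le C\|u_0-Q_{p_0}\|_X,\label{stab}\\
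\lim_{t\to\pm\infty}\|u(t)-Q_{p(t)}-e^{tA}u_\pm\|_X=0.\label{asym}
\end{gather}
If $u_0\in X^\infty$, then \eqref{asym} also holds in $H^m(\R^2)$ for every $m$.
\end{enumerate}
\end{thm}

The same $p$ appears for both signs in \eqref{asym}, so the radiation changes neither the velocities nor the positions of the lumps. The norm of $X$ is natural for this problem. Rescaled lumps are arbitrarily small in $E$, whereas they all have the same norm in $X$. We do not treat the degenerate multi-lumps, for which some of the $z_j$ coincide.

\begin{remark}
The data in Theorem \ref{main} lie outside the known Cauchy theory. Equation \eqref{KP} is globally well-posed in $E$ by Ionescu--Kenig--Tataru \cite{IKT}, and locally well-posed in $H^{s,0}$ for $s>1/2$ by \cite{G} and \cite{KSS}. Its flow is not $C^2$ in the inhomogeneous spaces $H^{s_1,s_2}$ by \cite{MST2}. This is consistent with Theorem \ref{main} because the norm of $X$ is stronger at low frequencies. For the KP-II equation, which has no lumps, see Hadac--Herr--Koch \cite{HHK} for the small data theory in $X$.
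\end{remark}

Our starting point is the method of Hoshiya \cite{Ho}. By the duality principle (\cite{FLLS}, \cite{FS}), an orthonormal Strichartz estimate is a Schatten bound for a propagator. Such a bound passes from the free to the perturbed propagator through the Duhamel formula, because the truncation in time is bounded in Schatten spaces (\cite{GK}). We apply this idea to the Lax equation of \eqref{KP},
\begin{equation}\label{lax}
i\partial_y\phi=(-\partial_x^2+u(x,y))\phi,
\end{equation}
in which $y$ plays the role of time. In \cite{Ho} the potential is split into two Kato smooth factors. An element of $X$ is only a distribution, so we prove the required truncation estimate directly. This gives the following result on the scattering operator $S(u)$ of \eqref{lax}, which is defined in Section 2.

\begin{thm}\label{entire}
The map $u\mapsto S(u)-1$, defined on $X\cap L^1_yL^\infty_x$, extends to an entire map from $X$ to the Hilbert--Schmidt class. Its derivative at $0$ is unitary.
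\end{thm}

Bounds in the operator norm for the Dyson series with potentials in $X$ are due to Hadama (\cite{Ha1}, \cite{Ha2}). We need the Hilbert--Schmidt norm in order to invert $S$, and we need large potentials in order to reach $Q_p$. From Theorem \ref{entire} we construct a map $\Psi(N,p)$ which puts $n$ lumps on the radiation described by a small Hilbert--Schmidt operator $N$. Transferring stability from the zero solution by a transformation of this kind is a known strategy (see \cite{MV}, \cite{MT} and \cite{KT}). The main points here are that $\Psi$ is smooth in the critical norm and that its range contains a full neighborhood of $Q_{p_0}$.

Section 2 contains the proof of Theorem \ref{entire}. Section 3 constructs $\Psi$ and shows that it is a local diffeomorphism. Section 4 studies the flow in these coordinates and completes the proof of Theorem \ref{main}.

\subsubsection*{\textbf{Notations}}
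\begin{itemize}
\item We set $D=-i\partial_x$, $\hat g(k)=\int e^{-ikx}g(x)dx$ and $E_k=e^{ikx-ik^2y}$. For a function on $\R^2$, $\hat u$ is its Fourier transform and $\tilde u$ is its Fourier transform in the first variable. Inner products are antilinear in the first entry.
\item $\HS$ is the Hilbert--Schmidt class on $L^2(\R)$, and $\|N\|$ is the operator norm. We write $N(k,l)$ for the kernel in the Fourier variables, so that $\widehat{Ng}(k)=\int N(k,l)\hat g(l)dl$.
\item $\FR$ is the dense subspace of $\HS$ spanned by $|g\rangle\langle h|$ with $\hat g,\hat h\in C_c^\infty(\R)$.
\item We set $N(t)=e^{4itD^3}Ne^{-4itD^3}$ and $(\sigma N)(k,l)=\sgn(k-l)N(k,l)$.
\end{itemize}

\section{Schr\"odinger equation with critical time-dependent potentials}
In this section we estimate the Dyson series of \eqref{lax}. The first subsection treats its first two terms, and the second subsection deduces the bounds for all the others. For $u\in L^1_yL^\infty_x$ we put $u^\sharp(y)=e^{iyD^2}u(\cdot,y)e^{-iyD^2}$ and
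\[
B_m(u)=\int_{y_1>\dots>y_m}u^\sharp(y_1)\cdots u^\sharp(y_m)\,dy,\qquad S(u)=1+\sum_{m\ge1}(-i)^mB_m(u).
\]
By the Duhamel formula, every solution $\phi\in C(\R;L^2)$ of \eqref{lax} has limits $\phi_\pm=\lim_{y\to\pm\infty}e^{iyD^2}\phi(y)$, and $\phi_+=S(u)\phi_-$. We write $\phi(y)=U_\pm(y)\phi_\pm$. If $u$ is real, the operators $U_\pm(y)$ are unitary and
\begin{equation}\label{dS}
\frac{d}{d\epsilon}S(u+\epsilon h)\Big|_{\epsilon=0}=-i\int_\R U_+(y)^*h(\cdot,y)U_-(y)\,dy,\qquad h\in L^1_yL^\infty_x.
\end{equation}

\subsection{\textbf{Free estimate and Christ--Kiselev type lemma}}
We first work on the dense subspace $X_0=\{u\in X:\tilde u\in L^1(\R^2)\}$. The kernel of $B(u):=B_1(u)$ is $(2\pi)^{-1}\hat u(\xi,\eta)$, where
\begin{equation}\label{kl}
\xi=k-l,\quad \eta=l^2-k^2,\quad d\xi d\eta=2|\xi|\,dkdl,\quad \xi^3+3\eta^2/\xi=4(k^3-l^3).
\end{equation}
This change of variables is a bijection from $\{k\ne l\}$ to $\{\xi\neq0\}$. Hence $B$ extends to a unitary map $X\to\HS$. For $N\in\FR$, the density of $e^{-iyD^2}Ne^{iyD^2}$ is $\rho_N=(2\pi)^{-1}\iint N(k,l)E_k\overline{E_l}\,dkdl$, and \eqref{kl} gives
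\begin{equation}\label{OT}
\big\||D|^s\rho_N\big\|_{L^2(\R^2)}^2=\frac12\iint|k-l|^{2s-1}|N(k,l)|^2dkdl\quad(s>0),\qquad \partial_x\rho_{N(t)}=e^{tA}\partial_x\rho_N.
\end{equation}
For $s=1/2$ the first formula is the orthonormal form of the identity of Ozawa--Tsutsumi \cite{OT}.

For $v,w\in\R^2$ let $[v,w]=v_2w_1-v_1w_2$ and $W(v)=e^{i(v_1x+2v_2D)}$. Then $W(v)W(w)=e^{i[v,w]}W(v+w)$. We write $W[f]=\int f(v)W(v)dv$. Since $e^{iyD^2}xe^{-iyD^2}=x+2yD$, we have
\begin{equation}\label{weyl}
u^\sharp(y)=\frac1{2\pi}\int\tilde u(\xi,y)W(\xi,y\xi)\,d\xi,\qquad B(u)=\frac1{2\pi}W[f],\qquad f(v)=\frac{\tilde u(v_1,v_2/v_1)}{|v_1|}.
\end{equation}
The map $u\mapsto f$ is a bijection from $X_0$ to $L^1\cap L^2$, and $\|f\|_2^2=4\pi\|u\|_X^2$. Thus $\|W[f]\|_{\HS}^2=\pi\|f\|_2^2$. For a bounded function $\mu$ on $\R$ we define
\[
f*_\mu g(v)=\int_{\R^2}f(v-w)g(w)\mu([v,w])\,dw.
\]
If $\mu(s)=e^{is}$, then $W[f*_\mu g]=W[f]W[g]$. Dilating the second coordinate, we obtain
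\begin{equation}\label{twist}
\|f*_\mu g\|_2\le(\pi/|h|)^{1/2}\|f\|_2\|g\|_2\qquad\text{for }\mu(s)=e^{ihs},\ h\neq0.
\end{equation}
The next lemma allows us to insert the time ordering.

\begin{lemma}\label{CK}
If $\mu(s)=e^{is}1_{\{\pm s>0\}}$, then $\|f*_\mu g\|_2\lesssim\|f\|_2\|g\|_2$ for all $f,g\in L^1\cap L^2$.
\end{lemma}

\begin{proof}
By \eqref{twist} it is enough to treat the sign $+$. Fix a real even Schwartz function $\varrho$ such that $\hat\varrho(0)=1$ and $\hat\varrho$ is supported in $[-1/2,1/2]$. Set $\chi(s)=\int_{-\infty}^s\varrho$.

\noindent(step1) We replace $1_{\{s>0\}}$ by $\chi$. The difference $r=1_{\{s>0\}}-\chi$ is integrable, and $\hat r(h)=(1-\hat\varrho(h))/(ih)=O(\langle h\rangle^{-1})$. The functions $r_\epsilon(s)=(2\pi)^{-1}\int\hat r(h)e^{-\epsilon h^2}e^{ihs}dh$ are uniformly bounded and tend to $r(s)$ for $s\neq0$. By \eqref{twist} and dominated convergence, the multiplier $e^{is}r(s)$ satisfies the desired bound, since $\int\langle h\rangle^{-1}|1+h|^{-1/2}dh<\infty$. From now on $\mu(s)=e^{is}\chi(s)$.

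\noindent(step2) We reduce the claim to a linear estimate. Expand $\|f*_\mu g\|_2^2$ as an integral in $(v,w,w')$ and substitute $v=q+q'$, $w=q'-e$, $w'=q-e$. With $F_e(q)=f(q+e)\overline{g(q-e)}$ and $Y=[e,q+q']$, this gives
\begin{gather*}
\|f*_\mu g\|_2^2=4\int de\iint F_e(q)\overline{F_e(q')}K_e(q,q')\,dqdq',\\
K_e(q,q')=e^{2i[q,q']}\chi(Y+[q,q'])\chi(Y-[q,q']).
\end{gather*}
We have $4\int\|F_e\|_2^2de=\|f\|_2^2\|g\|_2^2$. So it suffices to show that $I=\iint F(q)\overline{F(q')}K_e\,dqdq'$ satisfies $|I|\lesssim\|F\|_2^2$, uniformly in $e\ne0$. As $K_e$ is bounded, we may take $F\in C_c^\infty$. The group $SL_2(\R)$ preserves $[\cdot,\cdot]$ and is transitive on $\R^2\setminus\{0\}$. Hence we may also take $e=(-1,0)$, for which $Y=q_2+q_2'$.

Let $M(Y,\theta)=\int\chi(Y+s)\chi(Y-s)e^{-is\theta}ds$. It vanishes for $|\theta|>1$, and
\[
M(Y,\theta)=\iint\varrho(\tau)\varrho(\tau')1_{\{2Y>\tau+\tau'\}}\int_{\tau-Y}^{Y-\tau'}e^{-is\theta}ds\,d\tau d\tau'.
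\]
Where the indicator differs from $1_{\{Y>0\}}$, the inner integral has modulus at most $|\tau+\tau'|$. Using also $\hat\varrho(\theta)=1+O(|\theta|)$, we obtain, uniformly in $Y$,
\begin{equation}\label{M}
M(Y,\theta)=1_{\{Y>0\}}\frac{2\sin(Y\theta)}{\theta}+O(1),\qquad|\theta|\le1.
\end{equation}
Write $a=q_2$ and $a'=q_2'$. We insert $K_e=(2\pi)^{-1}\int_1^3M(a+a',h-2)e^{ih[q,q']}dh$ into $I$, integrate in $q_1,q_1'$, and replace $h$ by $\lambda=haa'$. The result is
\[
I=\frac1{2\pi}\int d\lambda\iint M\Big(a+a',\frac\lambda{aa'}-2\Big)\tilde F(\lambda/a,a)\overline{\tilde F(\lambda/a',a')}\,\frac{da}{|a|}\frac{da'}{|a'|}.
\]
Here $\iint|\tilde F(\lambda/a,a)|^2|a|^{-1}dad\lambda=2\pi\|F\|_2^2$. It remains to show that the kernel $M(a+a',\lambda/(aa')-2)$ is bounded on $L^2(da/|a|)$, uniformly in $\lambda\neq0$.

\noindent(step3) Fix the signs of $a$ and $a'$. The kernel vanishes unless $\lambda aa'>0$. Put $|a|=|\lambda/2|^{1/2}e^{-s}$ and $|a'|=|\lambda/2|^{1/2}e^{s'}$, so that $\theta=\lambda/(aa')-2=2(e^{s-s'}-1)$. By \eqref{M}, the kernel on $L^2(ds)$ is
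\[
1_{\{a+a'>0\}}1_{\{|s-s'|\le1/3\}}\frac{\sin\big((\lambda/a-2a)+(\lambda/a'-2a')\big)}{s-s'}+O(1_{\{|s-s'|\le1\}}).
\]
The error term is bounded by Young's inequality. The factor $1_{\{a+a'>0\}}$ equals $0$, $1$ or $1_{\{\pm(s+s')>0\}}$, so it is constant on each of the two quadrants where $ss'>0$. There the main term is a combination of two truncated Hilbert transforms, multiplied on both sides by unimodular functions. On the other two quadrants it is at most $(|s|+|s'|)^{-1}$ in modulus, and Hilbert's inequality applies.
\end{proof}

\subsection{\textbf{Scattering operator}}
The higher order terms are controlled by a bisection argument, which we borrow from the extension theorem for rough paths of Lyons \cite{Ly}.

\begin{proof}[Proof of Theorem \ref{entire}]
Let $u\in X_0$. For $v=(\xi,y\xi)$ and $w=(\xi',y'\xi')$ we have $[v,w]=\xi\xi'(y-y')$. Hence \eqref{weyl} gives
\[
B_2(u)=\frac1{4\pi^2}\iint f(v)f(w)e^{i[v,w]}1_{\{v_1w_1[v,w]>0\}}W(v+w)\,dvdw.
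\]
We split $f$ according to the sign of the first coordinate and use Lemma \ref{CK}. This yields $\|B_2(u)\|_{\HS}\le C_2\|u\|_X^2$. Define $C_1=1$ and
\[
C_m=(2^{m/2}-2)^{-1}\sum_{j=1}^{m-1}C_jC_{m-j},\qquad m\ge3.
\]
We prove $\|B_m(u)\|_{\HS}\le C_m\|u\|_X^m$ by induction. Let $m\ge3$ and $\epsilon>0$. The formula $\ell(I)=\|1_I(y)u\|_X^2+\epsilon\int_I\|u(\cdot,y)\|_\infty dy$ defines a finite measure without atoms. By repeated bisection we divide $\R$ into $2^r$ intervals of measure $2^{-r}\ell(\R)$. Let $R_r$ be the sum of $B_m(1_Iu)$ over these intervals. If $I_-$ and $I_+$ are the left and right halves of $I$, then
\[
B_m(1_Iu)-B_m(1_{I_+}u)-B_m(1_{I_-}u)=\sum_{j=1}^{m-1}B_j(1_{I_+}u)B_{m-j}(1_{I_-}u).
\]
Therefore $\|R_r-R_{r+1}\|_{\HS}\le2^r(2^{-r-1}\ell(\R))^{m/2}\sum_jC_jC_{m-j}$. Also $\|R_r\|\le2^r(2^{-r}\ell(\R)/\epsilon)^m\to0$. Summing over $r\ge0$ gives $\|B_m(u)\|_{\HS}\le C_m\ell(\R)^{m/2}$, and we let $\epsilon\to0$.

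By comparison with the Catalan numbers, $\varphi(\tau)=\sum C_m\tau^m$ is finite for small $\tau>0$. Since $(2^{m/2}-2)^{-1}\le4\cdot2^{-m/2}$ for $m\geq3$, we have $\varphi(\sqrt2\tau)\le\sqrt2\tau+2C_2\tau^2+4\varphi(\tau)^2$. So $\varphi$ is finite everywhere. By polarization each $B_m$ extends to a continuous homogeneous polynomial $X\to\HS$ with the same bound. Hence $\sum(-i)^mB_m$ is entire, and its derivative at $0$ is $-iB$.

Finally let $u\in X\cap L^1_yL^\infty_x$. The functions $1_{\{|y|<1/\epsilon\}}e^{-\epsilon D^2}u\in X_0$ tend to $u$ in $X$ and almost everywhere, and they are bounded by $\|u(\cdot,y)\|_\infty$. Their Dyson series thus converge strongly to that of $u$. So the extension agrees with $S(u)-1$.
\end{proof}

\section{Coordinates near a multi-lump}
In this section we parametrize a neighborhood of $Q_{p_0}$. The algebraic formulas come from the dressing method of Zakharov--Shabat \cite{ZS} and from the inverse scattering theory of \cite{Ma}, \cite{FA} and \cite{Zh}. We use them only for operators of finite rank, and then pass to $\HS$ by Theorem \ref{entire}.

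Let $P$ be the projection onto $L^2(0,\infty)$. For $(x,y)\in\R^2$ let
\[
N_{x,y}=Pe^{ixD-iyD^2}Ne^{-ixD+iyD^2}P,
\]
where $x$ is a parameter and $e^{ixD}g=g(x+\cdot)$. For $N\in\FR$ with $\|N\|<1$ we define
\begin{gather*}
\cM(N)=-2\partial_x^2\log\det(1+N_{x,y}),\qquad \Theta(N,p)=\det\big(\langle F_j,(1+N_{x,y})^{-1}F_{j'}\rangle\big)_{j,j'},\\
\Psi(N,p)=\cM(N)-2\partial_x^2\log\Theta(N,p).
\end{gather*}
We write $p_0=(z^0,c^0)$.

\begin{thm}\label{chart}
There exists $\epsilon>0$ such that $\Psi$ extends to a $C^\infty$ map from
\[
\mathcal O=\{(N,z,c):N=N^*,\ \|N\|_{\HS}<\epsilon,\ |z-z^0|<\epsilon,\ c\in\C^n\}
\]
to the real part of $X$, with the following properties.
\begin{enumerate}
\item $\|\Psi(N,p)-Q_p\|_X\lesssim\|N\|_{\HS}$ on $\mathcal O$, and each derivative of $\Psi(N,p)-Q_p$ in $(N,c)$ is bounded on $\mathcal O$.
\item $\Psi$ is a diffeomorphism from a neighborhood of $(0,p_0)$ onto a neighborhood of $Q_{p_0}$.
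\end{enumerate}
\end{thm}

The proof uses two known facts. The first consists of the binary Darboux transformation and the Gram determinant solutions.

\begin{lemma}[\cite{ZS}, \cite{MS}, \cite{Hi}]\label{darboux}
Let $V$ be real and smooth. Let $\phi$ and the entries of the row $\Phi=(\phi_1,\dots,\phi_m)$ be smooth solutions of \eqref{lax} with potential $V$. Assume that they decay rapidly with all derivatives as $x\to+\infty$, locally uniformly in the other variables. Let $C$ be a constant Hermitian matrix such that $G=C+\int_x^\infty\Phi^*\Phi\,dx'$ is invertible everywhere, and set $u=V-2\partial_x^2\log|\det G|$.
\begin{enumerate}
\item The function $\phi-\Phi G^{-1}\int_x^\infty\Phi^*\phi\,dx'$ solves \eqref{lax} with potential $u$.
\item If $V=0$ and $\Phi$ also depends on $t$ with $\partial_t\Phi=-4\partial_x^3\Phi$, then $u$ solves \eqref{KP}.
\end{enumerate}
\end{lemma}

The second is the existence of the asymptotic velocity.

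\begin{lemma}\label{vel}
Let $t\to\pm\infty$, with a fixed sign.
\begin{enumerate}
\item Let $\omega$ be real and smooth on an open set of full measure in $\R^d$. Let $a_t$ be uniformly bounded functions such that $a_t(t\,\cdot)$ converges locally uniformly to a continuous function $a$. Then $e^{-it\omega(-i\nabla)}a_te^{it\omega(-i\nabla)}$ converges strongly to the Fourier multiplier $a(-\nabla\omega)$.
\item Let $\omega_t$ be real polynomials of degree at most three which converge to $\omega$, with $\omega''\not\equiv0$, and let $x_t\to x_0$. Then $e^{-it\omega_t(D)}1_{(tx_t,\infty)}e^{it\omega_t(D)}\to1_{\{\pm(\omega'(D)+x_0)<0\}}$ strongly.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\omega_t=\omega$ in the first case, and let $V_t$ be the conjugate of the position operator divided by $t$. On the Fourier side $e^{i\theta\cdot V_t}$ maps $\hat g(k)$ to $e^{it(\omega_t(k-\theta/t)-\omega_t(k))}\hat g(k-\theta/t)$, so it converges strongly to $e^{-i\theta\cdot\nabla\omega}$. By L\'evy's continuity theorem, the spectral measures of $V_t$ are tight and converge weakly to those of $-\nabla\omega$. In the second case the limit measures have no atoms. This gives both claims in the weak operator topology. Applying it also to the squared moduli gives strong convergence.
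\end{proof}

\subsection{\textbf{Multi-lumps and their eigenfunctions}}
Let $e_1,\dots,e_{2n}\in L^2(0,\infty)$ be the linearly independent functions $e^{iz_js}$, $se^{iz_js}$. We write the orthogonal projection onto the span of $F_1,\dots,F_n$ as
\[
\Pi=\sum_{r,r'}\mm_{rr'}|e_r\rangle\langle e_{r'}|.
\]
Near $Z_j=\infty$ we may replace $F_j$ by $(1+s/Z_j)e^{iz_js}$. Hence the matrix $\mm$ and the function $\log\Theta_p-\sum_j\log(1+|Z_j|^2)$ depend smoothly on $z$ and on $(Z_1,\dots,Z_n)$ in the product of $n$ Riemann spheres. Let $\mm_\infty$ be the value of $\mm$ at $(\infty,\dots,\infty)$. Then
\begin{equation}\label{mbound}
|\mm-\mm_\infty|\lesssim\sum_j\langle Z_j\rangle^{-1},\qquad|\partial^\gamma\mm|\lesssim_\gamma\sum_j\langle Z_j\rangle^{-2}
\end{equation}
for every derivative $\partial^\gamma$ of positive order in $(x,y,c)$. These bounds are uniform in $c$ and locally uniform in $z$.

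For $p$ in a compact set we have $\langle Z_j\rangle\approx\langle(x,y)\rangle$. So $\mm-\mm_\infty$, $\partial_x\log\Theta_p$ and all their derivatives in $p$ are symbols of order $-1$ in $(x,y)$. We will often use
\begin{equation}\label{interp}
\|\partial_xf\|_X^2\le\int\|f(\cdot,y)\|_{2}\|\partial_xf(\cdot,y)\|_{2}\,dy.
\end{equation}
It shows that $Q_p\in X^\infty\cap L^1_yL^\infty_x$ and that $p\mapsto Q_p\in X$ is smooth.

\begin{lemma}\label{param}
The derivative of $p\mapsto Q_p$ is injective on $\C^{2n}=\R^{4n}$.
\end{lemma}

\begin{proof}
$\Theta_p$ is a polynomial of degree $2n$ in $(x,y)$, with top order part $\Theta^{\rm top}=C(z)\prod_j|x-2z_jy|^2$ and $C(z)>0$. Denote by a dot the derivative along $(\dot z,\dot c)$, and suppose $\dot Q=0$. Then $\dot\Theta/\Theta$ is affine in $x$ and tends to $\dot C/C$ as $x\to\infty$, so it equals this constant. Comparing the top order parts gives $\sum_j\re\big(y\dot z_j/(x-2z_jy)\big)=0$. The points $z_j,\bar z_j$ are distinct, so $\dot z=0$ and $\dot\Theta=0$. The part of $\dot\Theta$ of degree $2n-1$ is now $2\Theta^{\rm top}\sum_j\re\big(\dot c_j/(x-2z_jy)\big)$. Hence $\dot c=0$.
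\end{proof}

The functions $f_j=Z_jE_{z_j}=(-i\partial_k+c_j)E_k|_{k=z_j}$ solve \eqref{lax} with zero potential, and $f_j(x+s,y)=E_{z_j}F_j(s)$. Lemma \ref{darboux} with $V=0$, $C=0$ and $\Phi=(f_1,\dots,f_n)$ gives the potential $Q_p$ and the transformation
\begin{equation}\label{T}
(T_yg)(x)=g(x)-\int_0^\infty\kappa(x,y,s)g(x+s)\,ds,\qquad\kappa=\sum_{r,r'}\mm_{rr'}e_r(0)\overline{e_{r'}(s)}.
\end{equation}
Note that $T_yf_j=0$. If $\mm$ is replaced by $\mm_\infty$, then $T_y$ becomes a Fourier multiplier $b(D)$. Its symbol is rational, has at most simple poles at the $\bar z_j$, vanishes at the $z_j$ and tends to $1$ at infinity. Thus $b(k)=\prod_j(k-z_j)/(k-\bar z_j)$, and $b(D)$ is unitary.

Let $\hat g\in C_c^\infty$. Then $\phi=T_ye^{-iyD^2}g$ is a Schwartz function of $x$ and solves \eqref{lax} with potential $Q_p$. By \eqref{mbound} and the free dispersive estimate,
\begin{equation}\label{jost}
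\|\phi-e^{-iyD^2}b(D)g\|_{W^{1,q}_x}\lesssim\langle y\rangle^{1/q-3/2},\qquad q=2,\infty.
\end{equation}
In particular $U_\pm(y)b(D)g=T_ye^{-iyD^2}g$ for the potential $Q_p$. Two such solutions satisfy
\begin{equation}\label{prod}
\|\overline{\phi_1}\phi_2\|_{L^q_x}+\langle y\rangle\|\partial_x(\overline{\phi_1}\phi_2)\|_{L^q_x}\lesssim\langle y\rangle^{1/q-1},\qquad q=2,\infty.
\end{equation}
Indeed, for two free waves and $|y|\ge1$, the explicit kernel of $e^{-iyD^2}$ shows that the product is $|y|^{-1}h_y(x/y)$ with $h_y$ bounded in the Schwartz class. The remaining terms are estimated by \eqref{jost}.

\subsection{\textbf{Finite rank case}}
Let $\Delta_\pm$ be the triangular truncation which multiplies a kernel by $1_{\{\pm(l-k)>0\}}$. For $\|N\|_{\HS}<1/2$ we define $K_0^\pm=1$, $K^\pm_{j+1}=\Delta_\pm(K^\pm_jN)$ and
\[
\Omega_\pm(N)=\sum_{j\ge0}(-1)^jK_j^\pm,\qquad\Sigma(N)=\Omega_+(N)\Omega_-(N)^{-1}.
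\]
We have $\|K_j^\pm\|_{\HS}\le\|N\|_{\HS}^j$ for $j\ge1$. So $\Sigma-1$ is holomorphic with values in $\HS$, and $\Sigma(N)=1+\sigma N+O(\|N\|_{\HS}^2)$. In the next proposition we allow $n=0$, in which case $\Psi=\cM$, $Q_p=0$ and $T_y=b(D)=1$.

\begin{proposition}\label{finite}
Let $N\in\FR$ be self-adjoint with $\|N\|_{\HS}<1/2$. Then $\Psi(N(t),p(t))$ solves \eqref{KP}. Moreover $\Psi(N,p)\in X\cap L^1_yL^\infty_x$ and
\begin{equation}\label{SPsi}
S(\Psi(N,p))=b(D)\Sigma(N)b(D)^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
Write $N=\sum_{\mu=1}^m\nu_\mu|g_\mu\rangle\langle g_\mu|$ with orthonormal $g_\mu$ and $\nu_\mu\neq0$. Let $\nu=\diag(\nu_\mu)$.

\noindent(step1) Let $G_0$ be the matrix in Lemma \ref{darboux} for the $m+n$ free solutions $e^{-iyD^2}g_\mu$, $f_j$ and $C=\diag(\nu^{-1},0)$. Taking the Schur complement of each of the two diagonal blocks, we obtain
\[
\prod_j|E_{z_j}|^{-2}\det G_0=\det\nu^{-1}\det(1+N_{x,y})\,\Theta(N,p)=\Theta_p\det G.
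\]
Here $G-\nu^{-1}$ is the matrix of the form $\langle\cdot,(1-\Pi)\cdot\rangle_{L^2(0,\infty)}$ on the functions $(e^{-iyD^2}g_\mu)(x+\cdot)$. The middle expression does not vanish, because $1+N_{x,y}>0$. Hence $\Psi(N,p)=-2\partial_x^2\log|\det G_0|$. Under $\partial_t=-4\partial_x^3$, the function $g_\mu$ evolves into $e^{4itD^3}g_\mu$ and $f_j$ evolves into $e^{4iz_j^3t}(Z_j+12z_j^2t)E_{z_j}$. So the first claim follows from Lemma \ref{darboux}.

\noindent(step2) Since $0\le G-\nu^{-1}\le1$, we have $\|G^{-1}\|\le2\|N\|$. Let $\Phi$ be the row with entries $\phi_\mu=T_ye^{-iyD^2}g_\mu$. Differentiating the Schur complement gives $\partial_xG=-\Phi^*\Phi$, and $G\to\nu^{-1}$ as $x\to+\infty$. Thus
\begin{equation}\label{G}
G=\nu^{-1}+\int_x^\infty\Phi^*\Phi\,dx',\qquad\Psi(N,p)=Q_p+2\partial_x\tr(G^{-1}\Phi^*\Phi).
\end{equation}
As $\partial_xG^{-1}=O(\langle y\rangle^{-1})$, the function $\tr(G^{-1}\Phi^*\Phi)$ obeys the bounds in \eqref{prod}. Together with \eqref{interp} this gives $\Psi(N,p)\in X\cap L^1_yL^\infty_x$. It also shows that $\Psi(N,p)\to Q_p$ in $X$ when $N\to0$ with its range in a fixed finite dimensional space.

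\noindent(step3) Let $\hat g\in C_c^\infty$ and $\phi=T_ye^{-iyD^2}g$. By \eqref{G} and Lemma \ref{darboux} with $V=Q_p$, the function
\[
\varphi=\phi-\sum_\mu a_\mu\phi_\mu,\qquad a=G^{-1}\int_x^\infty\Phi^*\phi\,dx',
\]
solves \eqref{lax} with potential $\Psi(N,p)$. The column $a$ is bounded. Put $\chi_k^\pm=1_{\{\pm(D-k)>0\}}$. By \eqref{jost} and Lemma \ref{vel}(2), $a(2ky,y)$ converges as $y\to\pm\infty$, locally uniformly in $k$, to
\[
a^\pm(k)=\big(\nu^{-1}+(\langle g_\mu,\chi_k^\pm g_{\mu'}\rangle)_{\mu,\mu'}\big)^{-1}(\langle g_\mu,\chi_k^\pm g\rangle)_\mu.
\]
Lemma \ref{vel}(1) now gives $\varphi_\pm=b(D)\big(g-\sum_\mu a^\pm_\mu(D)g_\mu\big)$. For fixed $k$ we have
\[
g-\sum_\mu a_\mu^\pm(k)g_\mu=(1+N\chi_k^\pm)^{-1}g=\sum_{j\ge0}(-N\chi_k^\pm)^jg.
\]
The Fourier transforms of $(N\chi_k^\pm)^jg$ and $K_j^\pm g$ agree at the point $k$. Hence $\varphi_\pm=b(D)\Omega_\pm(N)g$, which proves \eqref{SPsi}.
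\end{proof}

\subsection{\textbf{Hilbert--Schmidt case}}
By Theorem \ref{entire}, $S$ has a holomorphic inverse from a neighborhood of $1$ in $1+\HS$ to a neighborhood of $0$ in $X$.

\begin{lemma}\label{Mext}
On a ball around $0$ in $\HS$, the map $S^{-1}\circ\Sigma$ is a bounded, Lipschitz and holomorphic extension of $\cM$.
\end{lemma}

\begin{proof}
Only the equality on $\FR$ needs a proof. Fix orthonormal $g_1,\dots,g_m$ with $\hat g_\mu\in C_c^\infty$, and let $N=\sum\Lambda_{\mu\mu'}|g_\mu\rangle\langle g_{\mu'}|$. By Proposition \ref{finite} with $n=0$ and the end of its step 2, we have $\cM(N)=S^{-1}(\Sigma(N))$ for all sufficiently small Hermitian $\Lambda$. Both sides are holomorphic in $\Lambda$ as distributions, so they agree whenever $N$ is in the ball.
\end{proof}

We denote the extension again by $\cM$. To treat $\Theta(N,p)$ we use the Banach space
\[
\cA=\{f\in L^\infty(\R^2):\partial_x^2f\in X\},\qquad\|f\|_\cA=\|f\|_\infty+\|\partial_x^2f\|_X.
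\]
It is an algebra, by the usual product estimate in $L^\infty\cap\dot H^{3/2}$:
\begin{equation}\label{alg}
\|fg\|_\cA\lesssim\|f\|_\infty\|g\|_\cA+\|f\|_\cA\|g\|_\infty.
\end{equation}
Indeed, let $\delta_h$ be the difference operator in $x$. For $m=2,3$, $\|\partial_x^2f\|_X^2$ is a multiple of $\int\|\delta_h^mf\|_2^2h^{-4}dh$, and each term in the Leibniz expansion of $\delta_h^3(fg)$ has at least two differences on one factor.

For $\im\zeta>0>\im\zeta'$ define
\[
\vartheta(N,\zeta,\zeta')=i(\zeta'-\zeta)\int_0^\infty e^{-i\zeta's}\big((1+N_{x,y})^{-1}e^{i\zeta\cdot}\big)(s)\,ds,\qquad\beta(k)=\frac{k-\zeta'}{k-\zeta}.
\]
The identity in the next lemma is a form of the vertex operator formula of \cite{DJKM}.

\begin{lemma}\label{vertex}
Let $(\zeta,\zeta')$ range over a relatively compact open subset of $\{\im\zeta>0>\im\zeta'\}$. For $N$ in a small ball of $\HS$, $\log\vartheta$ is a bounded holomorphic function of $(N,\zeta,\zeta')$ with values in $\cA$, and
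\begin{equation}\label{vert}
-2\partial_x^2\log\vartheta=\cM(\beta(D)^{-1}N\beta(D))-\cM(N).
\end{equation}
\end{lemma}

\begin{proof}
The function $\vartheta$ is holomorphic with values in $L^\infty$, and $|\vartheta-1|\lesssim\|N\|$. The right side of \eqref{vert} is bounded and holomorphic with values in $X$ by Lemma \ref{Mext}. So it suffices to prove \eqref{vert} for $N\in\FR$.

Let $Rg=i(\zeta'-\zeta)\big(\int_0^\infty e^{-i\zeta's}g\,ds\big)Pe^{i\zeta\cdot}$, which is an idempotent of rank one. We have
\[
\beta(D)g(s)=g(s)+i(\zeta-\zeta')\int_{-\infty}^se^{i\zeta(s-s')}g(s')ds'.
\]
If $g=Pg$, then $\beta(D)g$ is supported in $[0,\infty)$ and its Fourier transform vanishes at $\zeta'$. If $Pg=0$, then $P\beta(D)g$ is a multiple of $Pe^{i\zeta\cdot}$. These two facts give $(P-R)\beta(D)=\beta(D)P$. Therefore
\[
\det\big(1+(\beta(D)^{-1}N\beta(D))_{x,y}\big)=\det\big(1+(P-R)N_{x,y}\big)=\det(1+N_{x,y})\tr\big(R(1+N_{x,y})^{-1}\big).
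\]
The last trace is $\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chart}, except for part 2]
Let $\alpha$ be the matrix with entries $\alpha_{rr'}=\langle e_r,((1+N_{x,y})^{-1}-1)e_{r'}\rangle$. Up to constant factors, these entries are the derivatives of $(\vartheta-1)/(\zeta'-\zeta)$ of order at most one in each of $\zeta$ and $\zeta'$, taken at the points $(z_{j'},\bar z_j)$. By Lemma \ref{vertex} and Cauchy's estimates, $\alpha$ is a smooth $\cA$-valued function of $(N,z)$ near $(0,z^0)$. Its derivatives are bounded and $\|\alpha\|_\cA\lesssim\|N\|_{\HS}$.

By \eqref{mbound} and \eqref{interp}, $\mm$ and its derivatives in $c$ are bounded in $\cA$, uniformly in $c$. The symbol bounds show that $p\mapsto\mm$ is smooth in $\cA$. The quotient $\Theta(N,p)/\Theta_p$ is the determinant of the compression of $(1+N_{x,y})^{-1}$ to the range of $\Pi$, which equals $\det(1+\mm\alpha)$. Hence
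\begin{equation}\label{Psi}
\Psi(N,p)=Q_p+\cM(N)-2\partial_x^2\tr\log(1+\mm\alpha).
\end{equation}
For small $\epsilon$ the series of the logarithm converges in $\cA$, uniformly on $\mathcal O$. So \eqref{Psi} defines a smooth extension which satisfies part 1. By density it is real, and \eqref{SPsi} holds on $\mathcal O$.
\end{proof}

\subsection{\textbf{Completeness of squared eigenfunctions}}
It remains to invert the derivative of $\Psi$ at $(0,p)$. By Theorem \ref{entire}, the formula
\[
B^ph=i\,b(D)^{-1}\,\big(dS(Q_p)h\big)\,b(D)
\]
defines a bounded operator $B^p:X\to\HS$. This boundedness is the dual form of an orthonormal Strichartz estimate for the potential $Q_p$. Put $\psi_k=T_yE_k$. By \eqref{dS} and \eqref{jost}, for $h$ in the dense subspace $\partial_xC_c^\infty(\R^2)$ we have
\begin{equation}\label{Bp}
(B^ph)(k,l)=\frac1{2\pi}\iint h\,\overline{\psi_k}\,\psi_l\,dxdy.
\end{equation}
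In particular $B^ph$ is self-adjoint if $h$ is real. The following completeness result is proved by contour integration, as in the work of Kaup \cite{Ka} in one space dimension.

\begin{proposition}\label{complete}
$\dim_\C\ker B^p\le4n$.
\end{proposition}

\begin{proof}
(step1) We describe the poles of the eigenfunctions. By \eqref{T}, $\psi_k/E_k$ is rational in $k$, with poles of order at most two at the points $\bar z_j$ only. At infinity it equals $1-i\kappa(x,y,0)/k+O(k^{-2})$, and $\kappa(x,y,0)$ is real. Set $\psi_k^*=\overline{\psi_{\bar k}}$.

Let $\zeta$ be one of the $2n$ points $z_j,\bar z_j$, and put $\tau=k-\zeta$. We claim that there is a function $\chi(\tau)$, independent of $\bx=(x,y)$, such that
\begin{equation}\label{laurent}
\chi\psi_k=a_0(\bx)+a_2(\bx)\tau^2+O(\tau^3),\qquad\chi^{-1}\psi_k^*=\tau^{-2}\big(d_0(\bx)+d_2(\bx)\tau^2+O(\tau^3)\big).
\end{equation}
For $\zeta=z_j$ take $\chi=e^{ic_j\tau}$. The first expansion holds because $(-i\partial_k+c_j)\psi_k|_{k=z_j}=T_yf_j=0$. By the formula in Lemma \ref{darboux}(1), the principal part of $\psi_k^*$ at $z_j$ is a function of $\bx$ times that of the continuation of $\int_x^\infty f_jE_k^{-1}dx'$. The function $\int_x^\infty E_wE_k^{-1}dx'=E_wE_k^{-1}/(i(k-w))$ differs from $1/(i(k-w))$ by an entire function of $(k,w)$. Applying $-i\partial_w+c_j$ at $w=z_j$, we see that the principal part is a multiple of $\tau^{-2}(1+ic_j\tau)$. This gives the second expansion. For $\zeta=\bar z_j$ we take complex conjugates and $\chi=\tau^2e^{i\bar c_j\tau}$.

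Fix two points $\bx,\bx'$ and put $\Gamma(k)=\psi_k(\bx)\psi_k^*(\bx')$, $\Lambda(k)=\psi_k(\bx')\psi_k^*(\bx)$. By \eqref{laurent} these functions have no residues. Near $\zeta$ we write $\Gamma=\Gamma_{-2}\tau^{-2}+\Gamma_0+O(\tau)$, and similarly for $\Lambda$. Define
\[
H_\zeta(\xi)=\Lambda_{-2}\Gamma(\zeta+\xi)-\Gamma_{-2}\Lambda(\zeta-\xi),\qquad H_\pm=\sum_{\pm\im\zeta>0}H_\zeta.
\]
Then $H_\zeta$ is regular at $\xi=0$. With $v=a_0d_0$ and $w=a_0d_2-a_2d_0$, \eqref{laurent} gives
\begin{equation}\label{rank2}
H_\zeta(0)=\Lambda_{-2}\Gamma_0-\Gamma_{-2}\Lambda_0=v(\bx)w(\bx')-w(\bx)v(\bx').
\end{equation}

\noindent(step2) For real $\xi$ write
\[
\Gamma(l+\xi)\Lambda(l)=e^{i\xi(x-x')-i\xi(2l+\xi)(y-y')}(1+r(l)).
\]
The function $r$ is rational and has no real poles. The terms of order $1/l$ cancel, so $r(l)=O(l^{-2})$, locally uniformly in $\xi,\bx,\bx'$. Let $I(\xi)$ be the integral over $l\in\R$ of the exponential factor times $r(l)$.

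Except for finitely many $\xi$, the poles $\zeta$ and $\zeta-\xi$ are all distinct. The residues at $l=\zeta$ and $l=\zeta-\xi$ then add up to
\[
\Lambda_{-2}\Gamma'(\zeta+\xi)+\Gamma_{-2}\Lambda'(\zeta-\xi)=H_\zeta'(\xi).
\]
Thus $H_\pm'(\xi)$ is the sum of all residues in $\{\pm\im l>0\}$. As a contour integral, this sum is locally bounded in $\xi\in\R$. So the meromorphic functions $H_\pm$ have no real poles. Closing the contour in the half-plane where the exponential is bounded, we obtain
\[
I(\xi)=\pm2\pi iH_\pm'(\xi)\qquad\text{if }\pm\xi(y-y')<0.
\]
For large $|\xi|$ we have $|H_\zeta(\xi)|\lesssim e^{2\xi(y-y')\im\zeta}$, locally uniformly in $\bx,\bx'$. Consequently, for both signs of $y-y'$,
\begin{equation}\label{limit}
\lim_{L\to\infty}\int_{-L}^L\sgn(\xi)I(\xi)\,d\xi=2\pi i\big(H_-(0)-H_+(0)\big),
\end{equation}
and the integrals are bounded for large $L$, locally uniformly in $\bx,\bx'$.

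\noindent(step3) Let $h_1,h_2\in\partial_xC_c^\infty$. We use \eqref{Bp} with $k=l+\xi$, Fubini's theorem on $|\xi|\le L$, and \eqref{limit}. This gives
\[
\langle B^ph_2,\sigma B^ph_1\rangle_{\HS}-\langle Bh_2,\sigma Bh_1\rangle_{\HS}=\frac i{2\pi}\iint\overline{h_2(\bx)}h_1(\bx')\big(H_-(0)-H_+(0)\big)d\bx d\bx'.
\]
By \eqref{rank2} the right side is a form of rank at most $4n$. By density, the bounded operator $(B^p)^*\sigma B^p-B^*\sigma B$ has rank at most $4n$. On $\ker B^p$ it coincides with the unitary operator $-B^*\sigma B$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chart}, part 2]
Let $p=p_0$ and write the derivative of $\Psi$ at $(0,p)$ as $(N,\dot p)\mapsto\mathcal LN+\dot Q$. Differentiating \eqref{SPsi}, we obtain
\[
B^p\mathcal LN=i\sigma N,\qquad B^p\dot Q=0.
\]
If $\mathcal LN+\dot Q=0$, then $N=0$, and $\dot p=0$ by Lemma \ref{param}. So the derivative is injective. By Lemma \ref{param} and Proposition \ref{complete}, the functions $\dot Q$ are exactly the real elements of $\ker B^p$. For real $h\in X$ the operator $N=-i\sigma B^ph$ is self-adjoint, and $h-\mathcal LN$ is a real element of $\ker B^p$. So the derivative is also surjective, and the inverse function theorem applies.
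\end{proof}

\section{KP-I equation}
In this section we show that $\Psi(N(t),p(t))$ has the asymptotics \eqref{asym}, and then identify it with the solution of \eqref{KP}. We say that $v:\R\to X$ \emph{scatters} if $e^{-tA}v(t)$ converges in $X$ as $t\to+\infty$ and as $t\to-\infty$.

\subsection{\textbf{Large time behavior}}

\begin{proposition}\label{scatter}
If $(N,p)\in\mathcal O$, then $\Psi(N(t),p(t))-Q_{p(t)}$ scatters.
\end{proposition}

\begin{proof}
For $\hat g\in C_c^\infty$, van der Corput's lemma and the one-dimensional Strichartz estimate give
\begin{equation}\label{decay}
\|e^{4itD^3-iyD^2}g\|_{L^\infty_{x,y}}\lesssim|t|^{-1/3},\qquad\|e^{4itD^3-iyD^2}g\|_{L^6_{x,y}}\lesssim1.
\end{equation}

\noindent(step1) We show that $\cM(N(t))$ scatters for every $N$ in the ball of Lemma \ref{Mext}, self-adjoint or not. Since $\cM$ is Lipschitz, we may assume $N=\sum_\mu|g_\mu\rangle\langle h_\mu|\in\FR$. Let $g$ and $h$ be the rows obtained by applying $e^{4itD^3-iyD^2}$ to the $g_\mu$ and the $h_\mu$. The matrix $a=(1+\int_x^\infty h^*g\,dx')^{-1}$ is bounded uniformly in $(t,x,y)$, because $\|N\|<1$. We have $\partial_xa=ah^*ga$ and
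\[
\cM(N(t))=2\partial_x\tr(a\,h^*g)=2\tr\big(a\,\partial_x(h^*g)\big)+2\tr\big((a\,h^*g)^2\big).
\]
The last term tends to zero in $L^2(\R^2)$, since $g,h\to0$ in $L^8$ by \eqref{decay}. By \eqref{OT}, the entries of $\partial_x(h^*g)$ have the form $e^{tA}w$ with $w\in L^2$. Lemma \ref{vel}(2) with $\omega_t(k)=4k^3-y_tk^2$ and $(x_t,y_t)\to(x,y)$ shows that $a(t,tx,ty)$ converges locally uniformly in $(x,y)$. By Lemma \ref{vel}(1) with $\omega=\xi^3+3\eta^2/\xi$, it follows that $e^{-tA}\cM(N(t))$ converges in $L^2$.

To control low frequencies, recall that the indicator of a half-line is a bounded multiplier on $\dot H^{1/4}(\R)$. Since $\|a\|_{L^\infty_x}+\|\partial_xa\|_{L^1_x}\lesssim1$, the same is true for $a$, uniformly in $(t,y)$. Then \eqref{OT} with $s=1/4$ shows that $|D|^{-3/4}\cM(N(t))$ is bounded in $L^2$. The convergence in $X$ follows from $\|v\|_X\le\|v\|_2^{1/3}\||D|^{-3/4}v\|_2^{2/3}$.

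\noindent(step2) Let $\alpha(t)$ and $\vartheta(t)$ be the functions of Section 3.3 for the operator $N(t)$. We show that $\|\alpha(t)\|_\infty\to0$ and that the entries of $\partial_x^2\alpha(t)$ scatter. For $e\in L^1\cap L^2(0,\infty)$ we have $\sup_{x,y}\|N(t)_{x,y}e\|_2\to0$. This follows from \eqref{decay} if $N\in\FR$, and by density in general. Hence $\alpha(t)$ and $\log\vartheta(t)$ tend to zero in $L^\infty$.

As $\log\vartheta(t)$ is bounded in $\cA$, \eqref{alg} gives $\vartheta(t)-1-\log\vartheta(t)\to0$ in $\cA$. The operator $\beta(D)$ commutes with $e^{4itD^3}$. So \eqref{vert} and step 1 show that $\partial_x^2\vartheta(t)$ scatters for each $(\zeta,\zeta')$. By Cauchy's formula and dominated convergence, the same holds for its derivatives in $(\zeta,\zeta')$, and thus for $\partial_x^2\alpha(t)$.

\noindent(step3) Let $\mm(t)$ be the matrix $\mm$ for $p(t)$. It is bounded in $\cA$, and $\mm_\infty$ does not depend on $t$. By \eqref{alg} and step 2, $(\mm(t)\alpha(t))^2\to0$ in $\cA$. So \eqref{Psi} gives
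\[
\Psi(N(t),p(t))-Q_{p(t)}=\cM(N(t))-2\partial_x^2\tr(\mm_\infty\alpha(t))-2\partial_x^2\tr\big((\mm(t)-\mm_\infty)\alpha(t)\big)+o_X(1).
\]
The first two terms scatter. We show that the third tends to zero.

Let $f(t)$ be an entry of $\mm(t)-\mm_\infty$ and $v(t)$ an entry of $\alpha(t)$. Fix a time direction and $\varepsilon>0$. Choose $w$ with $\hat w\in C_c^\infty(\{\xi\ne0\})$ within distance $\varepsilon$ of $\lim e^{-tA}\partial_x^2v(t)$ in $X$, and put $v_1(t)=\partial_x^{-2}e^{tA}w$. The function $v_1(t)$ and its derivatives are bounded in $L^2$. They tend to zero in $L^\infty$ by van der Corput's lemma in $\eta$, and hence in $L^4$. Therefore $\limsup\|v(t)-v_1(t)\|_\cA\le\varepsilon$, and $\limsup\|f(t)(v(t)-v_1(t))\|_\cA\lesssim\varepsilon$. By \eqref{mbound}, $f(t)$ and its derivatives are bounded in $L^4$. So \eqref{interp} gives
\[
\|\partial_x^2(f(t)v_1(t))\|_X\lesssim\|f(t)\|_{W^{2,4}}\|v_1(t)\|_{W^{2,4}}\to0.
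\]
As $\varepsilon$ is arbitrary, the proof is complete.
\end{proof}

\subsection{\textbf{Asymptotic stability}}
We use two results on the Cauchy problem, which apply to \eqref{KP} after a rescaling of $u$ and $y$. By \cite[Theorem 1.1]{IKT}, there is a solution map for \eqref{KP} which is continuous from $E$ to $C([-T,T];E)$ for every $T$. By \cite[Theorem 1.1]{GM}, solutions are unique in $L^\infty([-T,T];H^{s,0})$ for $s>3/4$, where $H^{s,0}=\langle D\rangle^{-s}L^2(\R^2)$.

\begin{proof}[Proof of Theorem \ref{main}]
Choose $\delta$ so small that the local inverse of $\Psi$ in Theorem \ref{chart} is defined and Lipschitz on $\mathcal U$. For $u_0\in\mathcal U$ let $(N,p)=\Psi^{-1}(u_0)$. Then $(N(t),p(t))\in\mathcal O$ for all $t$, and we define
\[
u(t)=\Psi(N(t),p(t)).
\]
This function is jointly continuous in $(t,u_0)$ and smooth in $u_0$. Theorem \ref{chart} gives \eqref{stab}, and Proposition \ref{scatter} gives \eqref{asym}. It remains to treat regular data.

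For $a\in\R^2$ let $N^a=e^{ia_1D-ia_2D^2}Ne^{-ia_1D+ia_2D^2}$ and $p^a=(z,(c_j+a_1-2a_2z_j)_j)$. The kernel of $N^a$ is $e^{i(a_1\xi+a_2\eta)}N(k,l)$, with $\xi,\eta$ as in \eqref{kl}. By the definition of $\Psi$ and density,
\begin{equation}\label{equiv}
\Psi(N,p)(\cdot+a)=\Psi(N^a,p^a).
\end{equation}
Suppose $u_0\in\mathcal U\cap X^\infty$. Then $(N^a,p^a)=\Psi^{-1}(u_0(\cdot+a))$ is smooth for $a$ near $0$. Hence $\xi^j\eta^{j'}N(k,l)\in L^2$ for all $j,j'\geq0$. These norms do not change when $N$ is replaced by $N(t)$.

Conversely, differentiating \eqref{equiv} at $a=0$ expresses $\partial^\gamma\Psi(N,p)\in X$ as a continuous function of $p$ and of the kernels $\xi^j\eta^{j'}N$ with $j+j'\le|\gamma|$. Thus $u\in C(\R;X^\infty)$. By Theorem \ref{chart}(1), each $\partial^\gamma(u(t)-Q_{p(t)})$ is bounded in $X$ uniformly in $t$. Interpolation and the inequality $\|v\|_2^2\le2\|v\|_X\|\partial_xv\|_X$ then give \eqref{asym} in every $H^m$.

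Next choose self-adjoint $N_r\in\FR$ with $(1+|\xi|+|\eta|)(N_r-N)(k,l)\to0$ in $L^2$. The functions $\Psi(N_r(t),p(t))$ solve \eqref{KP} by Proposition \ref{finite}. By the preceding paragraph they converge to $u$ in $C([-T,T];L^2)$ for every $T$. So $u$ solves \eqref{KP}, and it is unique by \cite{GM}. The continuous extension to $\mathcal U$ is unique because $\mathcal U\cap X^\infty$ is dense.

Finally, if $u_0\in\mathcal U\cap E\cap X^\infty$, then $u$ coincides with the solution of \cite{IKT}, again by \cite{GM}. Any $u_0\in\mathcal U\cap E$ is a limit of such data in both $X$ and $E$, by Fourier truncation. The continuity of the two solution maps shows that they agree at $u_0$.
\end{proof}

\end{document}
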